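\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mthm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{ex*}{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\half}{\lfloor n/2\rfloor}

\begin{document}

\title[Sobolev limits of diffeomorphisms]{Bi-Lipschitz homeomorphisms that are not\\ Sobolev limits of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge5$ we construct a bi-Lipschitz homeomorphism, defined on a bounded smooth domain of $\RR^n$, which is not a limit of diffeomorphisms or of piecewise affine homeomorphisms in $W^{1,p}$, even weakly, for any $p>\max\{3,\half\}$. Together with the known examples for $p<\half$, this answers the Ball--Evans approximation problem in the negative for all $n\ge6$ and all $p\neq\half$.
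\end{abstract}

\maketitle

\section{Introduction}

In 2011 Iwaniec, Kovalev and Onninen \cite{IKO} showed that a planar $W^{1,p}$ homeomorphism, $1<p<\infty$, is a strong limit of diffeomorphisms. Hencl and Pratelli \cite{HP} added the case $p=1$, and Daneri and Pratelli \cite{DP} approximated planar bi-Lipschitz maps together with their inverses. The same question in $\RR^n$, for diffeomorphisms or for piecewise affine homeomorphisms, comes from nonlinear elasticity and is known as the Ball--Evans problem \cite{Ball}. It is one of the motivations of Brena and Campbell \cite{BC}, who study inverses of BV homeomorphisms onto metric surfaces in order to carry the planar grid techniques into space. Two recent preprints \cite{OA} give a positive answer for $n=3$, for all $1\le p<\infty$ and arbitrary bounded domains. Piecewise affine homeomorphisms are smoothed in dimensions three and four in \cite{CDV}.

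In the opposite direction, Hencl and Vejnar \cite{HV} and Campbell, Hencl and Tengvall \cite{CHT} found counterexamples for $n\ge4$ and $1\le p<\half$. Their maps have a Jacobian which changes sign. By a theorem of Hencl and Mal\'y \cite{HM} this cannot happen when $p>\half$, and we know of no counterexample in the literature in that range. We show that for $n\ge6$ approximation fails in the whole of this range, and that one bi-Lipschitz map serves for all exponents.

\begin{mthm}\label{main}
Let $n\ge5$. There are a bounded domain $\Omega\subseteq\RR^n$ with smooth boundary and a bi-Lipschitz map $f:\overline\Omega\to\RR^n$ with the following property. If $g_j$ are diffeomorphisms or piecewise affine homeomorphisms of $\Omega$ onto open subsets of $\RR^n$ and $g_j\to f$ in measure, then
$$
\lim_{j\to\infty}\int_\Omega|Dg_j|^p\,dx=\infty\quad\text{for every }p>\max\{3,\half\}.
$$
\end{mthm}

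Nothing is assumed about the images, the boundary values or the inverses of the maps $g_j$. For $n\ge6$ the threshold is $\half$, and an example at the end of the paper shows that it cannot be lowered. In combination with \cite{CHT} we obtain the following.

\begin{mthm}\label{mainplus}
Let $n\ge6$ and $1\le p<\infty$, $p\ne\half$. There is a $W^{1,p}$ homeomorphism of a bounded domain of $\RR^n$ which is not a $W^{1,p}$ limit of diffeomorphisms or of piecewise affine homeomorphisms. The same holds for $n=5$ and $p\notin[2,3]$.
\end{mthm}

We do not treat dimension four or the exponents excluded in Theorem \ref{mainplus}. Our argument uses the topology of $\Omega$ and gives no counterexample on a ball.

\subsection{Overview of the proof}
Kirby and Siebenmann \cite{KS} showed that some homeomorphisms between manifolds are not uniform limits of piecewise linear ones. By Sullivan's theorem \cite{Sul} such maps can be taken bi-Lipschitz; see McMillan \cite{McM} for a recent use of this circle of ideas on closed manifolds. An obstruction to uniform approximation, however, applies directly only when $p>n-1$. For smaller $p$, a bound on the energy controls the maps $g_j$ only on generic sets of dimension less than $p$.

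What survives for $p>\half$ is the linking number of two cycles of middle dimension, as was exploited in \cite{HM,HO}. We therefore look for a system of linking numbers which a topological embedding can realize but a smooth embedding cannot. Such a system is provided by Proposition \ref{link}, the main step of the paper.

We start from Kreck's observation \cite{Kre} that a $K3$ summand of a non-orientable four-manifold can be exchanged, topologically, for copies of $S^2\times S^2$. From it we build two homeomorphic hypersurfaces $N_0,N_1\subseteq\RR^n$, both mapping to the product $Y$ of a Klein bottle and a torus. The hypersurface $N_1$ lies in a tubular neighbourhood of a copy of $Y$. By Rokhlin's theorem, the map $N_0\to Y$ extends over neither side of any smooth embedding of $N_0$. We then add to the domain a copy of the exterior $G$ of $Y$. However $G$ is embedded, its complement maps to $Y$. As the cohomology of $Y$ is generated in degree one, the middle-dimensional linking numbers between $N_0$ and $G$ determine this map on $N_0$ well enough to produce a forbidden extension.

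In dimension five we argue differently, with two parallel copies of the Poincar\'e sphere.

\section{Preliminaries}

\subsection{Notation}
We identify $S^n$ with $\RR^n\cup\{\infty\}$. An \emph{embedding} of an open set $U\subseteq\RR^n$ is a homeomorphism of $U$ onto an open subset of $\RR^n$. We call it \emph{regular} if it is a $C^1$ diffeomorphism or if it is piecewise affine, that is, affine on each simplex of a locally finite triangulation of $U$. Homology and cohomology have coefficients in $\ZZ/2$ unless others are indicated.

We write $L$ for the M\"obius line bundle over $S^1$ and for its pullbacks, and $\RR^k$ also for the trivial bundle of rank $k$. A bundle and its total space share the same symbol, and $\times_{S^1}$ denotes the fibre product over $S^1$. Recall that $L\oplus L$ is trivial.

\subsection{Lipschitz and smooth structures}
\begin{thm}[Sullivan \cite{Sul}, see also {\cite[Section 4]{TV}}]\label{sullivan}
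Let $n\ge5$, let $f_0$ be an embedding of an open set $U\subseteq\RR^n$ and let $\delta>0$. There is a locally bi-Lipschitz embedding $f$ of $U$ with $|f-f_0|<\delta$.
\end{thm}

Smoothing theory is needed only to include piecewise affine maps. Let $M$ be a smooth manifold without boundary of dimension at least five. Concordance classes of smooth structures on $M$ correspond bijectively to homotopy classes of maps $M\to\mathrm{Top}/\mathrm O$. This holds also relative to a closed set and is compatible with taking the product with $\RR$. Concordant structures differ by an arbitrarily small isotopy. For these facts see \cite[Essay I, Theorems 4.1 and 5.1; Essay IV, Theorem 10.1]{KS}. The structure pulled back by a piecewise affine embedding is classified by a map which lifts to $\mathrm{PL}/\mathrm O$, and this space is $6$-connected (see \cite{HiMa} and \cite[Essay V]{KS}).

\begin{lemma}\label{smoothing}
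\textup{(a)} A regular embedding of an open subset of $\RR^5$ is a uniform limit of smooth embeddings.

\textup{(b)} Let $n\ge6$, let $N\subseteq\RR^n$ be a closed smooth hypersurface and let $Z\subseteq N$ be a closed four-dimensional submanifold. Let $g$ be a regular embedding of a tubular neighbourhood $N\times\RR$. Then there are a smooth structure on $N$, equal to the original one near $Z$, and a map $\iota:N\to N\times\RR$, homotopic to the inclusion, such that $g\circ\iota$ is a smooth embedding for the new structure.
\end{lemma}

\begin{proof}
A $C^1$ diffeomorphism can be approximated by smooth ones, so we may assume that the embedding is piecewise affine. In (a) the classifying map is null-homotopic, and the claim follows. In (b) it is homotopic to a map which factors through $N$ and is trivial near $Z$. This map defines the new structure on $N$. Its product with $\RR$ is concordant, hence isotopic, to the structure pulled back by $g$.
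\end{proof}

\subsection{Four-manifolds and framings}
We denote the signature by $\sigma$. It vanishes on closed stably parallelizable four-manifolds. By Rokhlin's theorem \cite{Rok}, it is divisible by $16$ on closed smooth spin four-manifolds. The $K3$ surface is simply connected and spin, with $\sigma(K3)=-16$.

Let $Z_*$ be the unit sphere bundle of $L\oplus\RR^3$, that is, the non-orientable $S^3$-bundle over $S^1$. Kreck \cite{Kre} observed that there is a homeomorphism
\begin{equation}\label{kreck}
Z_*\#K3\cong Z_*\#11(S^2\times S^2).
\end{equation}
Indeed, let $M$ be the closed simply connected topological four-manifold with form $-E_8$. Freedman's classification \cite{FQ} gives $K3\cong M\#M\#3(S^2\times S^2)$ and $M\#\overline M\cong8(S^2\times S^2)$. Carrying one summand $M$ around an orientation-reversing loop turns it into $\overline M$.

A $\mathrm{Pin}^-$ structure on a manifold $W$ is a spin structure on $TW\oplus\det TW$. It exists if and only if $w_2+w_1^2=0$. Every closed $\mathrm{Pin}^-$ four-manifold bounds a compact $\mathrm{Pin}^-$ five-manifold \cite{KT}.

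Let $N^{n-1}$ be a closed stably framed manifold, $Y^{n-4}$ a closed connected manifold and $\Psi:N\to Y$ a map. After smoothing $\Psi$, choose a regular value and a basis of the tangent space there. The fibre is then a stably framed three-manifold, and we denote its framed cobordism class by $\theta(\Psi)$. Up to sign, $\theta(\Psi)$ depends only on the homotopy class of $\Psi$. It vanishes if $N$ bounds a compact stably framed manifold over which $\Psi$ extends.

\subsection{Linking numbers}
For disjoint cycles $z,w$ in $S^n$ of positive dimensions $m$ and $n-1-m$, we write $\lk(z,w)\in\ZZ/2$ for their linking number. It is unchanged by homotopies which keep the cycles disjoint. Let $E\subseteq S^n$ be a compact $n$-manifold and $\eta\in H^m(E)$, and let $w$ be a cycle in $\partial E$ which is Poincar\'e dual to $\eta|_{\partial E}$. The relative cycle dual to $\eta$ has boundary $w$. Hence
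\begin{equation}\label{duality}
\langle\eta,z\rangle=\lk(z,w)\quad\text{for every $m$-cycle $z$ in }\inte E.
\end{equation}

\subsection{Sobolev maps on skeleta}
The following slicing argument is standard; compare \cite{HM,HO}.

\begin{lemma}\label{slicing}
Let $\Omega\subseteq\RR^n$ be open and let $K\subseteq\Omega$ be a finite union of smoothly embedded closed simplices of dimension less than $p$. Let $g_j$ be regular embeddings of $\Omega$ converging in measure to a continuous map $f$, with $\liminf_j\int_\Omega|Dg_j|^p<\infty$. Then for every $\varepsilon>0$ there are an index $j$ and a vector $v$ such that $|v|<\varepsilon$ and $|g_j(x+v)-f(x)|<\varepsilon$ for all $x\in K$.
\end{lemma}

\begin{proof}
Passing to a subsequence, we may assume that the energies are bounded and that $g_j\to f$ almost everywhere. By Fubini's theorem and Fatou's lemma, almost every small $v$ has two properties. First, for each simplex $\Delta$ of $K$, at almost every point of $\Delta+v$ all the $g_j$ are differentiable and $g_j\to f$. Second,
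$$
\liminf_j\sum_\Delta\int_{\Delta+v}|Dg_j|^p\,d\mathcal H^{\dim\Delta}<\infty.
$$
By Morrey's inequality a subsequence is equicontinuous on each $\Delta+v$, so it converges to $f$ uniformly on $K+v$. It remains to choose $v$ so small that $|f(x+v)-f(x)|<\varepsilon/2$ on $K$.
\end{proof}

\section{Main results}

\subsection{Two homeomorphic hypersurfaces}
In this subsection and the next one, $n\ge6$ and $d=n-6$. We first embed Kreck's manifold, after stabilization, in codimension two. As in the orientable case (see \cite{Rub}), this is done by embedding a manifold which it bounds.

\begin{lemma}\label{embed}
For some $r\ge0$ the manifold
$$
Z_0=Z_*\#K3\#r(S^2\times S^2)
$$
embeds smoothly in $\RR^6$ with normal bundle $\det TZ_0\oplus\RR$.
\end{lemma}

\begin{proof}
The manifold $Z=Z_*\#K3$ has $w_2=w_1^2=0$, so it bounds a compact connected $\mathrm{Pin}^-$ manifold $W$. Surgery on orientation-preserving circles, with framings compatible with the $\mathrm{Pin}^-$ structure, makes $w_1:\pi_1(W)\to\ZZ/2$ an isomorphism. A circle representing twice the generator of $\pi_1(Z)=\ZZ$ then bounds an embedded disc in $W$. Remove a tubular neighbourhood of this disc. We obtain a manifold $W'$ whose boundary $Z'$ comes from $Z$ by surgery on one circle, and $\pi_1(Z')\to\pi_1(W')=\ZZ/2$ is an isomorphism.

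Since $\dim W'=5$ and the pair $(W',Z')$ is $1$-connected, $W'$ can be built from a collar of $Z'$ with handles of index at least two \cite{Wall}. The $2$-handles, say $r$ in number, are attached along null-homotopic circles. Each changes the level set by a connected sum with an $S^2$-bundle over $S^2$, and the bundle is trivial because the level set is $\mathrm{Pin}^-$. The remaining handles, turned upside down, form a $\mathrm{Pin}^-$ handlebody $W_2$ with handles of index at most two and boundary $Z'\#r(S^2\times S^2)$. Undoing the surgery on the circle, we see that $Z_0$ is the boundary of a manifold $W_3$ obtained by attaching a single $3$-handle to $W_2$.

Let $\widehat W$ be the interval bundle of $\det TW_2$. It is a spin six-manifold with a two-dimensional spine, so it is parallelizable and immerses in $\RR^6$ \cite{Hir}. By general position the immersion can be made injective on the spine. Shrinking towards the spine, we obtain an embedding $\widehat W\subseteq S^6$. Its exterior is $2$-connected, again by general position.

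The attaching sphere of the $3$-handle lies in $\partial W_2\subseteq\partial\widehat W$, and so it bounds a singular $3$-disc in the exterior. The exterior is a simply connected six-manifold. Whitney's theorem \cite{Whi} therefore allows us to replace this disc, keeping its boundary, by an embedded one. The sphere carries three normal fields in $\partial\widehat W$: two from the attaching map and the normal of $W_2$. This framing extends over the disc because $\pi_2(SO(3))=0$. Thickening the disc along the first two fields, we obtain an embedding $W_3\subseteq S^6$. The normal bundle of $Z_0=\partial W_3$ is the sum of the normal line of $W_3$, which is $\det TZ_0$, and the collar direction.
\end{proof}

Let $\varphi_0:Z_0\to S^1$ be a smooth map which equals the projection of $Z_*$ away from the added summands and sends these into a short arc. It induces an isomorphism on $\pi_1$, has a section and has a regular fibre $F\cong S^3$. Moreover $\det TZ_0=\varphi_0^*L$.

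Let $D$ be the total space of $L\oplus\RR^3$ over $S^1$. Since $S^2\times S^2$ embeds in $\RR^5$, ambient connected sums give a hypersurface
$$
Z_1=Z_*\#(r+11)(S^2\times S^2)\subseteq D,
$$
disjoint from the zero section. Let $\varphi_1:Z_1\to S^1$ be the projection. By \eqref{kreck} there is a homeomorphism $h:Z_0\to Z_1$. After composing $\varphi_0$ with a reflection of $S^1$ if necessary, we have $\varphi_1\circ h\simeq\varphi_0$.

The unit circle bundle $\KK$ of $L\oplus\RR$ over $S^1$ is the Klein bottle. We set
$$
Y=\KK\times\TT^d,\qquad N_i=Y\times_{S^1}Z_i\quad(i=0,1),
$$
where $\TT^d$ is the $d$-torus, and we let $\Phi_i:N_i\to Y$ be the projection. The manifold $Y$ is aspherical, of dimension $n-4$, and the ring $H^*(Y)$ is generated by $H^1(Y)$. The manifolds $N_i$ are closed and connected, of dimension $n-1$. The map $\Phi_0$ induces an isomorphism on $\pi_1$ and has a section. By the covering homotopy property, $h$ lifts to a homeomorphism
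\begin{equation}\label{lift}
H:N_0\to N_1\quad\text{with}\quad\Phi_1\circ H\simeq\Phi_0.
\end{equation}

We now place both manifolds in $\RR^n$. Since $\KK\times\RR$ is an open subset of $L\oplus\RR$ and $\TT^d\times\RR$ embeds in $\RR^{d+1}$, there is an open embedding
\begin{equation}\label{fibrewise}
Y\times\RR\subseteq L\oplus\RR^{d+1}
\end{equation}
which commutes with the projections to $S^1$. By Lemma \ref{embed}, the normal bundle of $Z_0\subseteq\RR^6\subseteq\RR^n$ is $\varphi_0^*(L\oplus\RR^{d+1})$. Thus \eqref{fibrewise} embeds $N_0$ smoothly in $\RR^n$.

Adding $L\oplus\RR^2$ to both sides of \eqref{fibrewise}, we also obtain open embeddings
$$
Y\times_{S^1}D\subseteq L\oplus L\oplus\RR^{d+3}\cong S^1\times\RR^{n-1}\subseteq S^n.
$$
Hence $Y$ embeds in $S^n$ with a closed tubular neighbourhood $T$, whose projection we denote by $\pi:T\to Y$, in such a way that
\begin{equation}\label{tube}
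N_1\subseteq\inte T\setminus Y\quad\text{and}\quad\pi|_{N_1}=\Phi_1.
\end{equation}
We move a point of $Y$ to $\infty$ and put $G=S^n\setminus\inte T$. Then $N_1$ and $G$ are disjoint compact subsets of $\RR^n$. As $Y$ has codimension four, $G$ is connected and simply connected.

Let $c\subseteq Y$ be the image of a smooth section of $Y\to S^1$. Its normal bundle is $L\oplus\RR^d$. The map $\Phi_0$ is transverse to $c$, and we identify $\Phi_0^{-1}(c)$ with $Z_0$.

\begin{lemma}\label{obstruction}
Give $N_0$ any smooth structure which agrees with the original one near $Z_0$, and let $A$ be a compact parallelizable smooth manifold with $\partial A=N_0$. If $b:Y\to Y$ has non-zero degree modulo $2$, then $b\circ\Phi_0$ does not extend over $A$.
\end{lemma}

\begin{proof}
A framing of $A$ gives a stable framing of $N_0$. We claim that $\theta(\Phi_0)$, which is represented by the sphere $F\subseteq Z_0$, has order exactly two.

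Cut $c$ at the point $\Phi_0(F)$, and cut $Z_0$ along $F$. The resulting manifold $X$ is $K3\#r(S^2\times S^2)$ with two balls removed, so $\sigma(X)=\pm16$. A normal framing of the cut circle pulls back to a normal framing of $X$ in $N_0$, and this makes $X$ stably framed.

The normal frames at the two ends of the cut circle differ by a reflection. Also, the tangent of $c$ points inwards at one end and outwards at the other. These two reflections cancel, so the framed boundary of $X$ consists of two copies of $F$ with the \emph{same} framing. In particular $2\theta(\Phi_0)=0$.

Suppose that $F$ bounds a stably framed manifold $V$. Gluing two copies of $-V$ to $X$ gives a closed stably parallelizable manifold. Hence $\sigma(X)=2\sigma(V)$, that is, $\sigma(V)=\pm8$. But the union of $V$ and a four-ball is a closed smooth spin manifold, so this contradicts Rokhlin's theorem. The claim follows.

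After smoothing the maps, a regular fibre of $b\circ\Phi_0$ is the union of an odd number of regular fibres of $\Phi_0$. Each represents $\pm\theta(\Phi_0)=\theta(\Phi_0)$. Therefore $\theta(b\circ\Phi_0)\ne0$, and $b\circ\Phi_0$ does not extend.
\end{proof}

\subsection{Linking numbers with no smooth realization}
The complement of $G$ retracts onto $Y$. Enough of this property persists when $G$ is embedded in any other way.

\begin{lemma}\label{rigid}
Let $e$ be an embedding of a neighbourhood of $G$, and let $E=S^n\setminus e(\inte G)$. There is a map $\Psi:E\to Y$ such that $\Psi\circ e|_{\partial G}$ and $\pi|_{\partial G}$ induce the same homomorphism $H^*(Y)\to H^*(\partial G)$.
\end{lemma}

\begin{proof}
The set $E$ is a compact manifold, and we identify its boundary with $\partial G$ by means of $e$. By excision,
\begin{equation}\label{vanishing}
H^2(E,\partial E;R)\cong H^2(S^n,e(G);R)\cong H^1(G;R)=0\quad\text{for }R=\ZZ,\ \ZZ/2.
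\end{equation}
So the maps $\partial E\to\TT^d$ and $\partial E\to\KK\to S^1$ given by $\pi$ extend over $E$. Let $x:E\to S^1$ be the second extension. It remains to lift $x$ to $\KK$.

The projection $\KK\to S^1$ is a bundle of circle groups whose monodromy is inversion. The only obstruction to extending the given lift from $\partial E$ lies in $H^2(E,\partial E;\ZZ^x)$, where $\ZZ^x$ is the local system of integers twisted by $x^*L$. This group is finitely generated. By \eqref{vanishing} and the exact sequence
$$
0\to\ZZ^x\xrightarrow{\ 2\ }\ZZ^x\to\ZZ/2\to0,
$$
multiplication by $2$ is surjective on it. It is therefore finite, of odd order $k$.

Let $q:Y\to Y$ be the $k$-th power on the fibres of $\KK$ and the identity on $\TT^d$. Composition with $q$ multiplies the obstruction by $k$. Hence $q\circ\pi|_{\partial G}$ extends to a map $\Psi:E\to Y$. Since $k$ is odd, $q^*$ is the identity on $H^1(Y)$, and thus on $H^*(Y)$.
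\end{proof}

We now define the topological embedding. Choose a closed tubular neighbourhood $N_1\times[-1,1]$ and a slight closed thickening $G^+$ of $G$, disjoint from each other, with $N_1\times\{1\}$ facing $G^+$. Choose also a tubular neighbourhood $N_0\times[-1,1]\subseteq\RR^n$. After reflecting it if necessary, the map $H\times\mathrm{id}$ preserves orientation. On the side of $N_0\times\{1\}$ place a small homothetic copy $G_0^+$ of $G^+$, and let $G_0\subseteq G_0^+$ correspond to $G$.

Join $N_0\times\{1\}$ to $\partial G_0^+$ by a thin solid tube, and join $N_1\times\{1\}$ to $\partial G^+$ in the same way. Two equally oriented locally flat embeddings of an $(n-1)$-ball into a connected $(n-1)$-manifold are ambient isotopic, by the stable homeomorphism theorem (see \cite{KS}). So $H\times\mathrm{id}$ and the homothety $G_0^+\to G^+$, adjusted in thin boundary collars, extend over the tubes to a homeomorphism. Passing to interiors, we obtain a domain $U\supseteq N_0\cup G_0$ and an embedding $f_0$ of $U$. It equals $H$ on $N_0$ and maps $G_0$ onto $G$.

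\begin{prop}\label{link}
Let $1\le m\le n-4$. No regular embedding $g$ of a neighbourhood of $N_0\cup G_0$ satisfies
\begin{equation}\label{samelink}
\lk(g_*z,g_*w)=\lk(f_{0*}z,f_{0*}w)\quad\text{for all }z\in H_m(N_0),\ w\in H_{n-1-m}(G_0).
\end{equation}
\end{prop}

\begin{proof}
Suppose that $g$ does. Lemma \ref{rigid}, applied to $e=g\circ f_0^{-1}$, gives a map $\Psi:E\to Y$, where $E=S^n\setminus g(\inte G_0)$ contains $g(N_0)$ in its interior. Since $Y$ is aspherical and $\Phi_0$ is an isomorphism on $\pi_1$, there is a map $b:Y\to Y$ with
\begin{equation}\label{factor}
\Psi\circ g|_{N_0}\simeq b\circ\Phi_0.
\end{equation}

Let $\xi\in H^m(Y)$, and let $w$ be a cycle in $\partial G_0$ such that $f_{0*}w$ is Poincar\'e dual to $\pi^*\xi|_{\partial G}$. By Lemma \ref{rigid}, the cycle $g_*w$ is dual to $\Psi^*\xi|_{\partial E}$. We apply \eqref{duality} in $E$, then \eqref{samelink}, and then \eqref{duality} in $T$. For every $z\in H_m(N_0)$ this gives
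$$
\langle\Psi^*\xi,g_*z\rangle=\lk(g_*z,g_*w)=\lk(f_{0*}z,f_{0*}w)=\langle\pi^*\xi,H_*z\rangle=\langle\Phi_0^*\xi,z\rangle,
$$
where the last equality comes from \eqref{lift} and \eqref{tube}. Thus $\Phi_0^*b^*\xi=\Phi_0^*\xi$. Since $\Phi_0$ has a section, $b^*$ is the identity on $H^m(Y)$.

Let $u\in H^1(Y)$ be non-zero. By Poincar\'e duality and generation in degree one, there are $u_1,\dots,u_{n-5}\in H^1(Y)$ with $uu_1\cdots u_{n-5}\ne0$. Then $uu_1\cdots u_{m-1}$ is a non-zero class of degree $m$. It is fixed by $b^*$, so $b^*u\ne0$. Hence $b^*$ is bijective on $H^1(Y)$, and therefore surjective on $H^*(Y)$. In particular $b$ has non-zero degree modulo $2$.

Apply Lemma \ref{smoothing}(b), with $Z=Z_0$, in a thin tubular neighbourhood of $N_0$. The smooth hypersurface $g(\iota(N_0))$ divides $S^n$ into two compact parallelizable manifolds. The connected set $g(G_0)$ lies in the interior of one of them, so the other one, $A$, is contained in $E$. By \eqref{factor}, the restriction of $\Psi|_A$ to $\partial A\cong N_0$ is homotopic to $b\circ\Phi_0$. This contradicts Lemma \ref{obstruction}.
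\end{proof}

\subsection{Dimension five}
Let $P$ be the Poincar\'e homology sphere. It is the link of the singularity $x^2+y^3+z^5=0$ in $\CC^3$, so we may regard $U=P\times\RR^2$, with its product smooth structure, as a domain in $\RR^5$. By the double suspension theorem of Cannon and Edwards \cite{Can}, the join $S^1*P$ is homeomorphic to $S^5$. The complement of $S^1$ in the join is $P\times\RR^2$. Placing $\infty$ on $S^1$, we obtain an embedding $f_0$ of $U$. For every open disc $B\subseteq\RR^2$ centred at the origin, $S^5\setminus f_0(P\times B)$ deformation retracts onto the circle.

Let $B$ have radius $3$. Let $B_0,B_1$ be the closed discs of radius $1/2$ centred at $z_0=(-1,0)$ and $z_1=(1,0)$, and put $T_i=f_0(P\times B_i)$. The use of Rokhlin's theorem for knots in $S^5$ goes back at least to Lashof \cite{Las}. We use two parallel copies of $P$ because a single one could be knotted inside a small ball.

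\begin{prop}\label{five}
There is $\delta>0$ such that no regular embedding $g$ of a neighbourhood of $P\times\overline B$ satisfies $|g-f_0|<\delta$ on $P\times\{z_0,z_1\}$.
\end{prop}

\begin{proof}
Choose $\delta$ smaller than the distance from $f_0(P\times\{z_i\})$ to $\partial T_i$ for $i=0,1$, and suppose that $g$ exists. By Lemma \ref{smoothing}(a) we may assume that $g$ is smooth. Then $\Sigma_i=g(P\times\{z_i\})$ lies in $\inte T_i$, and it is homotopic there to $f_0(P\times\{z_i\})$. We orient both $\Sigma_i$ by a fixed orientation of $P$.

Let $X=S^5\setminus g(P\times B)$, and let $V$ be a Seifert manifold of $g(P\times\{0\})$. Since $V$ is spin and $P$ bounds the $E_8$ plumbing, Rokhlin's theorem gives $\sigma(V)\equiv8\pmod{16}$. Let $S$ be a Seifert matrix on $H_2(V;\RR)$, so that $S+S^T$ is the intersection matrix up to sign. The Hermitian matrices $\zeta S+\bar\zeta S^T$, $|\zeta|=1$, are non-singular with opposite non-zero signatures at $\zeta=1$ and $\zeta=-1$. One of them is therefore singular, and $a=\zeta^2\neq1$ satisfies $\det(aS+S^T)=0$.

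Let $\CC_a$ be the local system on $X$ with monodromy $a$ along the meridian. In the Mayer--Vietoris sequence of $X$ cut along $V$, the map $H_2(V;\CC)\to H_2(S^5\setminus V;\CC)$ has matrix $aS+S^T$. Hence
\begin{equation}\label{alexander}
H_*(X;\CC_a)\neq0.
\end{equation}

For $t_0,t_1\in\CC\setminus\{0,1\}$ with $t_0t_1=a$, consider the local system of rank one on $M=S^5\setminus(\Sigma_0\cup\Sigma_1)$ with monodromy $t_i$ along the meridian of $\Sigma_i$. We write $\beta$ for the total dimension of homology with these coefficients. A copy of $P\times S^1$ with non-trivial monodromy has $\beta=0$, so $\beta$ is additive when we cut along it. The product of $P$ and a disc with two holes has $\beta=2$ if the monodromy is non-trivial.

Cutting $M$ along $g(P\times\partial B)$ and using \eqref{alexander}, we obtain
$$
\beta(M)=\beta(X)+2>2.
$$
Now cut $M$ along $f_0(P\times\partial B)$, $\partial T_0$ and $\partial T_1$ instead. The outer piece is homotopy equivalent to a circle with monodromy $a^{\pm1}$, so it contributes $0$. The middle piece contributes $2$. On $T_i\setminus\Sigma_i$ the local system depends only on $t_i$. Duality gives
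$$
H_*(T_i\setminus\Sigma_i,\partial T_i;\CC)\cong H^{5-*}(T_i,\Sigma_i;\CC)=0.
$$
The twisted homology of this pair is computed by a finite complex whose matrices are Laurent polynomials in $t_i$. The complex is acyclic for $t_i=1$, hence for all but finitely many $t_i$. For a generic choice of $t_0$ we thus have $\beta(T_i\setminus\Sigma_i)=\beta(\partial T_i)=0$ for $i=0,1$. This gives $\beta(M)=2$, a contradiction.
\end{proof}

\subsection{Sobolev approximation}
\begin{proof}[Proof of Theorem \ref{main}]
Let $U$ and $f_0$ be the domain and the embedding constructed above for the given $n$. We claim that there are an open set $U'\Subset U$, a finite union $K\subseteq U'$ of smooth simplices of dimension at most $\max\{3,\half\}$, and $\delta>0$, such that
\begin{equation}\label{far}
\max_K|g-f_0|\ge\delta\quad\text{for every regular embedding $g$ of }U'.
\end{equation}
For $n=5$ this is Proposition \ref{five}.

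For $n\ge6$ let $m=\lfloor(n-1)/2\rfloor$, so that $m\le n-4$ and $n-1-m=\half$. Let $U'$ be a neighbourhood of $N_0\cup G_0$. Triangulate $N_0$ and $G_0$ smoothly, and let $K$ be the union of the $m$-skeleton of $N_0$ and the $\half$-skeleton of $G_0$. Take $\delta=\frac12\operatorname{dist}(N_1,G)$. If $|g-f_0|<\delta$ on $K$, the linear homotopy from $g$ to $f_0$ keeps the images of the two skeleta disjoint. Then \eqref{samelink} holds, which Proposition \ref{link} forbids. This proves \eqref{far}.

Choose a bounded domain $\Omega$ with smooth boundary such that $U'\Subset\Omega\Subset U$. Theorem \ref{sullivan} gives a locally bi-Lipschitz embedding $f$ of $U$ with $|f-f_0|<\delta/2$. By compactness, $f$ is bi-Lipschitz on $\overline\Omega$.

Let $g_j$ be regular embeddings of $\Omega$ converging to $f$ in measure. Suppose that $\liminf_j\int_\Omega|Dg_j|^p<\infty$ for some $p>\max\{3,\half\}$. By Lemma \ref{slicing} there are $j$ and $v$ such that $U'+v\subseteq\Omega$ and $|g_j(x+v)-f(x)|<\delta/2$ on $K$. Then $x\mapsto g_j(x+v)$ is a regular embedding of $U'$ which violates \eqref{far}.
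\end{proof}

\begin{proof}[Proof of Theorem \ref{mainplus}]
For $p>\max\{3,\half\}$ we take the map of Theorem \ref{main}. For $1\le p<\half$, the main result of \cite{CHT} provides a $W^{1,p}$ homeomorphism of a cube whose Jacobian takes both signs on sets of positive measure. The Jacobian of a regular embedding of a cube has one sign almost everywhere, so this homeomorphism is not a strong limit of such maps.
\end{proof}

We close by showing that the conclusion of Theorem \ref{main} fails below $\half$, whichever Lipschitz map $f$ and bounded domain $\Omega$ are chosen.

\begin{ex*}
Let $1\le p<\half$ and $k=\half-1$, and extend $f$ to a Lipschitz map of $\RR^n$. Scale a fixed periodic triangulation of $\RR^n$ by $\varepsilon\in(0,1)$, keep the $n$-simplices which meet $\Omega$, and let $K$ be their $k$-skeleton. Below, $C$ does not depend on $\varepsilon$. Move the values of $f$ at the vertices, by less than $\varepsilon$, into general position. Affine interpolation gives an injective map $u:K\to\RR^n$ with $|Du|\le C$ and $|u-f|\le C\varepsilon$. Since $n\ge2k+2$, the map $u$ extends to a piecewise affine homeomorphism $\tilde u$ of $\RR^n$ \cite{Gug}.

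Each $n$-simplex of the barycentric subdivision is the join of a face in $K$ and the opposite face. Write its points as $(1-s)x'+sx''$ with $x''\in K$, and let $\rho$ send such a point to $x''$ when $s>0$. For small $\tau>0$, let $\rho_\tau$ replace $s$ by $\lambda(s)$, where $\lambda$ fixes $0$ and $1$, sends $\tau$ to $1-\tau$ and is affine in between. The maps $\rho_\tau$ are non-degenerate piecewise smooth homeomorphisms with $|D\rho_\tau|\le C/s$. As $\tau\to0$, we have $\rho_\tau\to\rho$ and $D\rho_\tau\to D\rho$ almost everywhere. By Whitehead's secant approximation \cite[\S\S8--9]{Mun}, we may replace them by piecewise affine embeddings with the same properties.

For almost every $x$, each affine piece of $\tilde u$ at $\rho(x)$ agrees with $u$ on $K$ near $\rho(x)$. Hence $D(\tilde u\circ\rho_\tau)\to D(u\circ\rho)$ almost everywhere. Since $p<k+1$, we have $\int_\Omega s^{-p}\le C$, and dominated convergence gives
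$$
\lim_{\tau\to0}\int_\Omega|D(\tilde u\circ\rho_\tau)|^p=\int_\Omega|D(u\circ\rho)|^p\le C.
$$
Moreover $|u\circ\rho-f|\le C\varepsilon$. A diagonal choice of $\varepsilon$ and $\tau$ therefore yields piecewise affine homeomorphisms which converge to $f$ in measure with bounded $p$-energy.
\end{ex*}

\end{document}
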